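\documentclass{amsart}
\usepackage{amssymb}

\title[Curved flats and complex signatures]{Curved flats and the complex signature of a path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cP}{{\mathcal P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\length}{\operatorname{length}}

\newtheorem{mytheorem}{Theorem}
\newtheorem{mylemma}[mytheorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{mydefinition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\section{Introduction}
A nonlinear equation often becomes tractable once it is recognized as the flatness of a whole family of connections. Ferus and Pedit \cite{FP} found a particularly simple instance. A map into a symmetric space is a {\em curved flat}, meaning that its tangent spaces are abelian, exactly if its derivative can be multiplied by an arbitrary {\em spectral} parameter without destroying integrability. They used this to construct solutions. It also gives a condition on boundaries: if a loop bounds a curved flat, then all connections of the family have trivial holonomy around it. The Taylor coefficients of this holonomy in the spectral parameter are the iterated integrals of the loop, whose collection is known as its {\em signature}.

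For paths in $\R^d$ it is well understood when the signature is trivial. After the work of Chen \cite{Chen} on piecewise regular paths, Hambly and Lyons \cite{HL} proved that this happens for a rectifiable path precisely if it is tree-like. See \cite{BGLY} for rough paths and \cite{STT} for a recent elementary proof. For paths in $\C^d$, whose iterated integrals involve the $dz_j$ but not their conjugates, the theorem is false: by Cauchy's theorem every loop in $\C$ has trivial signature. Boedihardjo and Geng \cite{BG} met this difficulty when they compared a real path with its rotation by a root of unity. They dealt with that case, and pointed out that the correct uniqueness theorem over $\C$ is unknown. The same question occurs in the center problem for Abel equations, where loops with trivial signature appear as {\em universal centers}. The closest result known to us is due to Brudnyi \cite{Br}. He showed that such a loop is contractible in every neighborhood of the polynomial hull of its image. He also proved a converse under additional hypotheses, which include a Lipschitz triangulation of the hull. The hull of a rectifiable curve need not be triangulable.

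In this paper we settle the question for all rectifiable paths in $\C^d$. {\em A loop has trivial signature if and only if it bounds a Lipschitz curved flat, and this happens if and only if it bounds a Lipschitz disc inside its polynomial hull} (Theorem~\ref{th:main}). Moreover, among all paths with given initial point and signature there is a unique shortest one. The tree of the real theory is replaced by a space of non-positive curvature (Theorem~\ref{th:cat}).

One direction is the argument of Ferus and Pedit, carried out for Lipschitz maps (Section~\ref{sec:spectral}). For the other we first show that a loop with trivial signature, no part of which has trivial signature, bounds a holomorphic disc (Section~\ref{sec:irreducible}). Here we rely on the theory of hulls of curves, which goes back to Wermer \cite{W1}, Bishop \cite{Bi} and Alexander \cite{Al}. The discs force the space of signatures to have non-positive curvature (Section~\ref{sec:geometry}), and the required curved flat is then obtained as a geodesic cone (Section~\ref{sec:filling}).

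\section{Signatures and complex curved flats}

All paths are continuous and rectifiable, lengths refer to the Hermitian norm of $\C^d$, and $D\subset\C$ is the open unit disc. For a path $\gamma:[a,b]\to\C^d$ and a word $w=j_1\dots j_n$ in the letters $1,\dots,d$ we put
\[
S_w(\gamma)=\int_{a<t_1<\dots<t_n<b}d\gamma_{j_1}(t_1)\cdots d\gamma_{j_n}(t_n),
\qquad S_\emptyset(\gamma)=1 .
\]
The {\em signature} is the formal series $S(\gamma)=\sum_w S_w(\gamma)e_w$, where $e_w=e_{j_1}\cdots e_{j_n}$ and the variables $e_1,\dots,e_d$ do not commute. It is {\em trivial} if $S(\gamma)=1$. We shall use the following standard facts, cf.\ \cite{Chen,HL}.
\begin{itemize}
\item[(S1)] The signature does not depend on the parametrization. It takes concatenations to products and the reversed path to the inverse.
\item[(S2)] Each product $S_vS_w$ is a finite linear combination of the $S_u$, with coefficients independent of the path.
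\item[(S3)] If paths $\gamma_k$ of bounded length converge uniformly to $\gamma$, then $S_w(\gamma_k)\to S_w(\gamma)$ for every $w$.
\end{itemize}

\begin{mydefinition}
A Lipschitz map $\phi:\bar D\to\C^d$ is called a {\em curved flat} if
\begin{equation}\label{flat}
d\phi_j\wedge d\phi_k=0\quad\text{almost everywhere, for all } j,k .
\end{equation}
Equivalently, the image of $d\phi$ lies in a complex line at almost every point.
\end{mydefinition}

The name is justified as follows. Let $\mathfrak g=\mathfrak k+\mathfrak p$ belong to a symmetric space. In \cite{FP} a curved flat is described by a solution $A_0+A_1$ of the Maurer--Cartan equation whose $\mathfrak p$-part satisfies $[A_1\wedge A_1]=0$. The $\mathfrak k$-part is then flat and can be gauged away on the disc. What remains is $A_1=d\Phi$ for a map $\Phi$ into $\mathfrak p$ with $[d\Phi\wedge d\Phi]=0$. If $\mathfrak g$ is complex and $\Phi=\sum\phi_jM_j$ with $M_j\in\mathfrak p$, then
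\[
\frac12[d\Phi\wedge d\Phi]=\sum_{j<k}[M_j,M_k]\,d\phi_j\wedge d\phi_k .
\]
Thus \eqref{flat} says that $\phi$ gives a curved flat in every complex symmetric space, for every choice of the $M_j$.

\section{Examples}\label{sec:examples}

\begin{example}
For a map into $\R^d\subset\C^d$, condition \eqref{flat} means that $d\phi$ has rank at most one. Homotopies of this kind describe trivial holonomy in the real case, see \cite{Tlas}.
\end{example}

\begin{example}
Every Lipschitz map into $\C$ is a curved flat, and so is its composition with a holomorphic map into $\C^d$. In particular the loop $(e^{it},e^{2it})$ bounds a curved flat. For the loop $(e^{it},e^{-it})$ we have $S_{12}=-2\pi i$, and it will follow that it does not.
\end{example}

\begin{example}\label{ex:hull}
The {\em polynomial hull} $\widehat\Gamma$ of a compact set $\Gamma\subset\C^d$ consists of all $z$ with $|p(z)|\le\max_\Gamma|p|$ for every polynomial $p$. We call $\Gamma$ {\em polynomially convex} if $\widehat\Gamma=\Gamma$. Alexander's theorem \cite{Al} states:
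\begin{quote}
If $\Gamma$ is compact, connected and of finite length, then $\widehat\Gamma\setminus\Gamma$ is empty or a purely one-dimensional analytic subset of $\C^d\setminus\Gamma$.
\end{quote}
For such $\Gamma$ every Lipschitz map $\phi:\bar D\to\widehat\Gamma$ is a curved flat. Indeed, $\Gamma$ and the singular points of $\widehat\Gamma\setminus\Gamma$ form a set of area zero. By the area formula, $d\phi$ has real rank at most one almost everywhere on its preimage. Elsewhere $d\phi$ maps into the tangent line of a complex curve.
\end{example}

\begin{example}
The set $\{(z,w)\,;\,w^2=z^3-z,\ |z|\le2\}$ is a polynomially convex surface of genus one with a single boundary curve $\gamma$. By Stokes' theorem $\int_\gamma p\,dq=0$ for all polynomials $p,q$. But $\gamma$ is not contractible in the surface, so by Theorem~\ref{th:main} its signature is not trivial. Bounding a complex curve is therefore not enough.
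\end{example}

\section{The spectral parameter}\label{sec:spectral}

Let $\phi:\bar D\to\C^d$ be Lipschitz. Following \cite{FP} we scale its derivative and consider the family of connections $A^\mu=\mu\sum_je_j\,d\phi_j$. A {\em frame} is a series $F^\mu=\sum_w\mu^{|w|}F_we_w$, with Lipschitz coefficients and $F_\emptyset=1$, which solves $dF^\mu=F^\mu A^\mu$. Comparing coefficients, this means
\begin{equation}\label{frame}
dF_{wj}=F_w\,d\phi_j\quad\text{almost everywhere.}
\end{equation}

\begin{mylemma}\label{lem:loop}
The following conditions on $\phi$ are equivalent:
\begin{enumerate}
\item $\phi$ is a curved flat;
\item the family $A^\mu$ has a frame;
\item $S(\phi\circ c)=1$ for every closed path $c$ in $\bar D$.
\end{enumerate}
\end{mylemma}

\begin{proof}
Assume (1) and construct the $F_w$ by induction on the length of $w$. The bounded form $F_w\,d\phi_j$ has distributional derivative $dF_w\wedge d\phi_j$. This vanishes if $w$ is empty, and for $w=vk$ it equals $F_v\,d\phi_k\wedge d\phi_j=0$. Hence the form has a Lipschitz primitive $F_{wj}$.

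Assume (2). We claim that for every path $c:[a,b]\to\bar D$
\[
F_{wj}(c(b))-F_{wj}(c(a))=\int_cF_w\,d\phi_j .
\]
By \eqref{frame} and Fubini's theorem this holds for almost all small translates of any polygon in $D$. Every path is a uniform limit of such polygons with bounded length, and both sides pass to the limit. By induction it follows that $F^1(c(b))=F^1(c(a))\,S(\phi\circ c)$. Since $F^1$ is invertible, we obtain (3).

Finally, for a rectangle $Q\subset D$ we have $S_{jk}(\phi\circ\partial Q)=\int_Qd\phi_j\wedge d\phi_k$. Thus (3) implies (1).
\end{proof}

If matrices $M_j$ are substituted for the $e_j$, the series $S(\mu\gamma)$ converges to the holonomy of $\mu\sum M_j\,dz_j$ along $\gamma$. Each $S_w(\gamma)$ is an entry of this holonomy for $\mu=1$ and suitable nilpotent matrices. So the signature is trivial exactly if all these connections have trivial holonomy.

\section{Irreducible loops}\label{sec:irreducible}

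Let $T=\R/\ell\Z$, and let $\gamma:T\to\C^d$ be a Lipschitz loop with trivial signature. We call $\gamma$ {\em irreducible} if $S(\gamma|_{[s,t]})\ne1$ whenever $0\le s<t<\ell$. This is automatic if $\gamma$ is injective.

\begin{mytheorem}\label{th:disc}
An irreducible loop $\gamma$ bounds a holomorphic disc. More precisely, there are a continuous map $h:\bar D\to\C^d$, holomorphic in $D$, and a homeomorphism $\beta:\partial D\to T$ with $h|_{\partial D}=\gamma\circ\beta$.
\end{mytheorem}

\begin{remark}\label{rem:tools}
Besides Alexander's theorem the proof uses four classical results. In the first two, $A$ is a uniform algebra on $T$ and $M\supset T$ is its compact space of characters. Elements of $A$ are regarded as functions on $M$.

(a) (Arens--Royden, \cite[Ch.~III]{Ga}.) The \v Cech group $H^1(M;\Z)$ is isomorphic to $A^{-1}/\exp A$, where $A^{-1}$ is the group of invertible elements.

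(b) (Bishop \cite{Bi}, see \cite[\S11]{W2}.) Let $f\in A$, and let $\Omega$ be a component of $\C\setminus f(T)$ over which all fibers of $f:M\to\C$ are finite. Then $f^{-1}(\Omega)$ is empty or a complex space of pure dimension one on which all elements of $A$ are holomorphic.

(c) (Fatou, Riesz, Koebe, Lindel\"of.) A non-constant bounded holomorphic function on $D$ has any given radial limit only on a null set. If it has a limit along a curve tending to $\partial D$, then the curve converges to a point of $\partial D$, and the limit is the radial limit at that point.

(d) (\cite[Ch.~10]{Po2}.) If a bounded simply connected domain has a boundary of finite length, then its Riemann map is continuous on $\bar D$ and absolutely continuous on $\partial D$.

The boundary behavior of discs ending on sets of finite length was studied by Pommerenke \cite{Po1} and by Globevnik and Stout \cite{GS}. Steps 4 and 5 below are in the spirit of their work, but we prove what we need.
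\end{remark}

\begin{proof}[Proof of the Theorem]
Since $S(\gamma)=1$, the coefficients $t\mapsto S_w(\gamma|_{[0,t]})$ of the frame along $\gamma$ are Lipschitz functions on $T$. Let $\cP$ be their linear span. It contains the constants and the components of $\gamma$. By (S2) it is an algebra, and by irreducibility and (S1) it separates the points of $T$. Since $dS_{wj}=S_w\,d\gamma_j$, it is closed under integration:
\begin{equation}\label{closed}
f,g\in\cP\quad\Longrightarrow\quad \Big(t\mapsto\int_0^tf\,dg\Big)\in\cP .
\end{equation}
Let $A$ be the uniform closure of $\cP$ in $C(T)$, let $M$ be its space of characters, and put $\Sigma=M\setminus T$.

\smallskip
{\em Step 1. $H^1(M;\Z)=0$.}
The cosets of $\exp A$ in $A^{-1}$ are open, so each contains some $f\in\cP$. Write $1/f$ as a uniform limit of $p_k\in\cP$. By \eqref{closed} the functions $\int_0^tp_k\,df$ lie in $\cP$. Hence their uniform limit $u(t)=\int_0^tdf/f$ lies in $A$, and $f=f(0)e^u\in\exp A$. Now apply (a). Because $H^1(T;\Z)\neq0$, it follows that $\Sigma$ is not empty.

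\smallskip
{\em Step 2. $\Sigma$ is a complex curve.}
Let $m\in\Sigma$. By compactness there are $f_1,\dots,f_k\in\cP$ which vanish at $m$ and have no common zero on $T$. The vectors $c\in\C^k$ for which $\sum c_if_i$ has a zero on $T$ fill a Lipschitz one-parameter family of complex hyperplanes, and so form a null set. Hence there is $f\in\cP$ with $f(m)\notin f(T)$.

We claim that the fiber of $f$ over each $z\notin f(T)$ is finite. Suppose that it contains distinct points $m_1,m_2,\dots$. The Lipschitz functions in $A$ form a Banach space, in which each condition $g(m_i)=g(m_j)$, $i\ne j$, defines a proper closed subspace. By Baire's theorem some Lipschitz $g\in A$ separates all the $m_i$. The set $Y=(f,g)(T)\subset\C^2$ is connected and of finite length, and $(f,g)(M)\subset\widehat Y$. The line $\{z\}\times\C$ misses $Y$. By Alexander's theorem it meets $\widehat Y$ in a compact analytic subset, that is, in a finite set. This contradicts the choice of $g$.

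By (b), a neighborhood of $m$ is a complex curve. The conformal structure of its branches does not depend on $f$, because the elements of $A$ are holomorphic on them and separate points. Normalization therefore gives a Riemann surface $R$ and a finite proper map $\nu:R\to\Sigma$ which is one-to-one over the complement of a discrete set. The functions $g\circ\nu$, $g\in A$, are bounded and holomorphic, and on no component are they all constant. In particular no component of $R$ is compact.

\smallskip
{\em Step 3. The components of $\Sigma$ are discs.}
We use cohomology with integer coefficients and compact supports. In the exact sequence
\[
H^0(M)\to H^0(T)\to H^1_c(\Sigma)\to H^1(M)=0
\]
the first map is onto, since $T$ is connected. Hence $H^1_c(\Sigma)=0$. The sheaf $\mathcal S=\nu_*\Z/\Z$ is supported on the discrete set of points with more than one branch. Since $H^0_c(R)=0$, we have an exact sequence
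\[
0\to H^0_c(\Sigma;\mathcal S)\to H^1_c(\Sigma)\to H^1_c(R)\to0 .
\]
Thus $\mathcal S=0$, so that $\nu$ is a homeomorphism, and $H_1(R)\cong H^1_c(R)=0$ by Poincar\'e duality. Each component of $R$ is therefore simply connected. As it carries a non-constant bounded holomorphic function, it is a disc.

We obtain a homeomorphism $H$ from $D$ onto a component of $\Sigma$ such that $f\circ H$ is holomorphic for all $f\in A$. The component is closed in $\Sigma$, so $H(\zeta)$ accumulates only on $T$ as $\zeta$ tends to $\partial D$.

\smallskip
{\em Step 4. $H$ extends continuously to $\bar D$.}
Let $f\in\cP$ be such that $F=f\circ H$ is not constant. All cluster values of $F$ at $\partial D$ lie in $f(T)$. Hence over each component of $\C\setminus f(T)$ the map $F$ is proper and has a finite degree. Put
\[
E_x=\{t\in T\,;\,\Re f(t)=x\},\qquad L_x=\{\zeta\in D\,;\,\Re F(\zeta)=x\}.
\]
Call $x\in\R$ {\em regular} if $L_x$ contains no critical point of $F$, the set $E_x$ is finite, and $\Re f$ has a non-zero derivative at each point of $E_x$. Since $f$ is Lipschitz, almost every $x$ is regular.

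Let $x$ be regular. On each component of $L_x$ the function $\Im F$ is strictly monotone. So the component is an open arc whose two ends tend to $\partial D$, and $F$ maps it onto a vertical segment with endpoints in the finite set $f(E_x)$. This segment contains the midpoint of two consecutive points of $f(E_x)$, and each such midpoint has finitely many preimages. Therefore $L_x$ has finitely many components. By (c) each of them is a crosscut, joining two different points of $\partial D$. We orient it by increasing $\Im F$, and speak of its {\em lower} and {\em upper} end.

Suppose that $\Re F$ has no limit at some $\zeta_0\in\partial D$. Then $L_x$ accumulates at $\zeta_0$ for all $x$ in an interval. For every regular $x$ in this interval one of the crosscuts must end at $\zeta_0$. By (c) the radial limit of $\Re F$ at $\zeta_0$ equals all these $x$, which is absurd. Thus $\Re (f\circ H)$ extends continuously to $\bar D$ for every $f\in\cP$. These real parts separate the points of the compact space $M$, so $H$ extends continuously. Let $\beta:\partial D\to T$ be its boundary map.

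The map $\beta$ is not constant on any arc, since otherwise all $f\circ H$ would be constant. Its degree is not zero. For otherwise each $f\circ\beta$ would have winding number zero about all points outside $f(T)$. Then $f\circ H$ would map $D$ into the null set $f(T)$, and again be constant.

\smallskip
{\em Step 5. Let $f$ and $F$ be as in Step 4. For almost every $x$, the map $H$ has different limits along different lower ends of $L_x$. The same holds for upper ends.}

Suppose that $x$ is regular and that $H$ tends to $t\in T$ along two ends of the same kind. Both ends then lie over one short vertical segment $\sigma$ ending at $f(t)$. This segment is contained in a component $\Omega$ of $\C\setminus f(T)$ over which $F$ has degree $k\ge2$. There are countably many components, so it suffices to show that for fixed $\Omega$ this happens only for a null set of $x$.

The domain $\Omega$ is bounded and simply connected, and its boundary has finite length. Since $H$ is injective, we can choose $g\in\cP$ such that $G=g\circ H$ separates the $k$ points of one unramified fiber over $\Omega$. If $\zeta_1(z),\dots,\zeta_k(z)$ are the preimages of $z$, then
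\[
\Delta(z)=\prod_{i\ne j}\big(G(\zeta_i(z))-G(\zeta_j(z))\big)
\]
is a bounded holomorphic function on $\Omega$ which does not vanish identically. It tends to zero along $\sigma$, because two of the values $G(\zeta_i(z))$ tend to $g(t)$.

Let $\varphi:D\to\Omega$ be a Riemann map. By (c) the curve $\varphi^{-1}(\sigma)$ converges to a point $\eta\in\partial D$ with $\varphi(\eta)=f(t)$, and $\Delta\circ\varphi$ has radial limit zero at $\eta$. By (c) again, the points with this radial limit form a null set. By (d) its image under $\varphi$ has length zero. So $x=\Re f(t)$ lies in a null set, as claimed.

\smallskip
{\em Step 6. $\beta$ is a homeomorphism.}
Orient $\partial D$ counterclockwise, and $T$ so that $\beta$ has positive degree. Suppose that $\beta$ is not a homeomorphism. Then either its degree is at least two, or it runs backwards somewhere. In both cases some arc $J\subset T$ is traversed twice in the positive direction. That is, there are arcs $I_1,I_2\subset\partial D$ with disjoint interiors which $\beta$ maps onto $J$, taking initial points to the initial point and final points to the final point.

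Choose $f\in\cP$ such that $\Re f$ is not constant on $J$. Then $F=f\circ H$ is not constant. Choose a regular $x$, for which the conclusion of Step 5 holds, such that $E_x$ contains an interior point $t$ of $J$. After shrinking $J$, $I_1$ and $I_2$ we may assume $E_x\cap J=\{t\}$.

Assume first that $\Re f$ increases through $x$ at $t$. Then $\Re F<x$ at the initial point of $I_k$ and $\Re F>x$ at its final point. The finitely many disjoint crosscuts of $L_x$ all have $\{\Re F>x\}$ immediately to their right. So for one of them the initial point of $I_k$ lies on the left side and the final point on the right side. Its lower end converges to an interior point of $I_k$. Along this end $H$ tends to a point of $E_x\cap J$, that is, to $t$. Taking $k=1,2$ we obtain a contradiction to Step 5. If $\Re f$ decreases through $x$, the same argument applies to upper ends.

The components of $\gamma$ belong to $\cP$, and $h=(\gamma_1\circ H,\dots,\gamma_d\circ H)$ is the required disc.
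\end{proof}

\section{Geometry of the space of signatures}\label{sec:geometry}

Let $K$ be either $\C^d$ or a compact polynomially convex subset, and fix $o\in K$. We denote by $X$ the set of signatures of paths in $K$ starting at $o$. The words of length one determine the endpoint of a path, so there is a projection $\pi:X\to K$. For $g,g'\in X$ we define
\[
d(g,g')=\inf\{\length\alpha\,;\ \alpha\text{ a path in }K\text{ starting at }\pi(g),\ gS(\alpha)=g'\}.
\]
Such paths exist by (S1). By the Arzel\`a--Ascoli theorem and (S3) the infimum is attained. It follows that $d$ is a metric and that $\pi$ is $1$-Lipschitz. Every path $\alpha$ in $K$ starting at $\pi(g)$ has the {\em lift} $t\mapsto gS(\alpha|_{[a,t]})$, and the lift of a minimizer is a shortest curve from $g$ to $g'$. Thus $X$ is a geodesic space.

\begin{mylemma}\label{lem:lift}
Every Lipschitz curve $c:[a,b]\to X$ is the lift of $\pi\circ c$, and has the same length as $\pi\circ c$.
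\end{mylemma}

\begin{proof}
Subdivide $[a,b]$ and join consecutive points of $c$ by minimizers. The resulting paths in $K$ have bounded length and signature $c(a)^{-1}c(b)$. They converge uniformly to $\pi\circ c$ as the mesh tends to zero. By (S3) we obtain $S(\pi\circ c)=c(a)^{-1}c(b)$, and the same holds on subintervals. Hence $d(c(s),c(t))\le\length(\pi\circ c|_{[s,t]})$. Since $\pi$ is $1$-Lipschitz, the lengths agree.
\end{proof}

The curved flats of \cite{FP} are, under suitable regularity assumptions, intrinsically flat. Holomorphic discs are instead non-positively curved, and this leads to the following comparison. A {\em Hadamard surface} is a complete simply connected Riemannian surface of non-positive curvature.

\begin{mylemma}\label{lem:compare}
Let $c:T\to X$ be a simple closed Lipschitz curve, $t_1,\dots,t_n\in T$ distinct points, and $\varepsilon>0$. Then there are a Hadamard surface $Y$ and points $y_1,\dots,y_n\in Y$ with
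\[
d(c(t_i),c(t_j))-\varepsilon\le d_Y(y_i,y_j)\le\length(c|_I)+\varepsilon
\]
for both arcs $I\subset T$ between $t_i$ and $t_j$.
\end{mylemma}

\begin{proof}
By Lemma~\ref{lem:lift} the loop $\gamma=\pi\circ c$ is irreducible. Let $h$ and $\beta$ be given by Theorem~\ref{th:disc}, and put $\zeta_i=\beta^{-1}(t_i)$. The maximum principle gives $h(\bar D)\subset K$.

For $r<1$ the loop $\zeta\mapsto h(r\zeta)$, $\zeta\in\partial D$, is the convolution of $\gamma\circ\beta$ with the Poisson kernel. So it is not longer than $\gamma$. As $r\to1$ it converges uniformly to $\gamma\circ\beta$. Applying the lower semicontinuity of length to an arc and to its complement, we see that the lengths converge on every arc.

Let $\sigma_r$ be any path in $D$ from $r\zeta_i$ to $r\zeta_j$. On smaller discs $h$ is a curved flat. By Lemma~\ref{lem:loop} the signature of $h\circ\sigma_r$ equals that of the image of a circular arc, and by (S3) it tends to $c(t_i)^{-1}c(t_j)$. If the lengths of the $h\circ\sigma_r$ are bounded along a sequence $r\to1$, then after reparametrization a subsequence converges to a path in $K$. This path starts at $\gamma(t_i)$ and has signature $c(t_i)^{-1}c(t_j)$. Therefore
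\[
\liminf_{r\to1}\ \inf_{\sigma_r}\ \length(h\circ\sigma_r)\ge d(c(t_i),c(t_j)).
\]

Now let $Y$ be the disc $D$ with the complete metric
\[
\Big(|h'(\zeta)|^2+\frac{\delta}{(1-|\zeta|^2)^2}\Big)|d\zeta|^2,\qquad\delta>0 .
\]
The conformal factor equals $\sum_j|h_j'|^2+\delta\sum_{k\ge0}(k+1)|\zeta^k|^2$, so its logarithm is subharmonic and $Y$ is a Hadamard surface. Its metric dominates the one induced by $h$. The points $y_i=r\zeta_i$ have the required properties if we first choose $r$ close to $1$ and then $\delta$ small.
\end{proof}

Recall from \cite[Ch.~II.1]{BH} that a geodesic space is CAT(0) if and only if
\begin{equation}\label{CN}
d(p,m)^2\le\tfrac12d(p,q)^2+\tfrac12d(p,r)^2-\tfrac14d(q,r)^2
\end{equation}
for all points $p,q,r$ and every midpoint $m$ of $q$ and $r$. Hadamard surfaces and trees are CAT(0), and so are spaces obtained by gluing CAT(0) spaces at a point \cite[Ch.~II.11]{BH}.

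\begin{mytheorem}\label{th:cat}
The space $X$ is CAT(0). In particular, any two of its points are joined by a unique geodesic.
\end{mytheorem}

\begin{proof}
We reduce to simple closed triangles, as in \cite{LW}. First note a consequence of \eqref{CN} for points $q',r',m'$ of a CAT(0) space. If
\[
d(q',r')\ge a-\varepsilon,\qquad d(q',m')\le\tfrac a2+\varepsilon,\qquad d(m',r')\le\tfrac a2+\varepsilon,
\]
then $m'$ has distance $O(\sqrt\varepsilon)$ from the midpoint of $q'$ and $r'$. We call $m'$ an {\em approximate midpoint}.

Suppose that two different geodesics in $X$ have the same endpoints. They can meet only at equal arc length, so they contain two subsegments which form a simple closed curve. Apply Lemma~\ref{lem:compare} to the common endpoints and to the midpoints $m_1\neq m_2$ of these subsegments. In $Y$ the points corresponding to $m_1$ and $m_2$ are both approximate midpoints. Hence $d(m_1,m_2)=O(\sqrt\varepsilon)$ for all small $\varepsilon$, a contradiction. Thus geodesics are unique.

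Now consider a triangle with vertices $p,q,r$, and let $m$ be the midpoint of the side $qr$. By uniqueness, the two sides issuing from a vertex coincide up to some point and are disjoint afterwards. Call these three points $p_0,q_0,r_0$. If all three sides have a point in common, the triangle is the image of a tripod under a $1$-Lipschitz map which is isometric on each side. Then \eqref{CN} follows from the inequality in the tripod.

Otherwise $p_0,q_0,r_0$ span a simple closed triangle $c$, to which the segments $p_0p$, $q_0q$, $r_0r$ are attached. Apply Lemma~\ref{lem:compare} to $p_0,q_0,r_0$, and also to $m$ if it lies on $c$. Attach three segments of the same lengths to $Y$ at the points corresponding to $p_0,q_0,r_0$. In the resulting CAT(0) space we have points $p',q',r',m'$ corresponding to $p,q,r,m$. Since the sides are geodesics, distances between points on a common side are reproduced up to an error $\varepsilon$. In particular $m'$ is an approximate midpoint of $q'$ and $r'$. Moreover $d(p',m')\ge d(p,m)-\varepsilon$ by the Lemma and the triangle inequality. Letting $\varepsilon\to0$ in the inequality \eqref{CN} for $p',q',r'$, we obtain it for $p,q,r$.
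\end{proof}

\section{Filling loops by curved flats}\label{sec:filling}

We can now prove the uniqueness theorem for the complex signature. Every closed rectifiable path can be parametrized as in the statement.

\begin{mytheorem}\label{th:main}
Let $\gamma:\partial D\to\C^d$ be $\lambda$-Lipschitz with respect to arc length, and let $\Gamma$ be its image. Then the following are equivalent:
\begin{enumerate}
\item $\gamma$ has trivial signature;
\item $\gamma$ extends to a curved flat $\bar D\to\C^d$;
\item $\gamma$ extends to a Lipschitz map $\bar D\to\widehat\Gamma$.
\end{enumerate}
If they hold, there is a $4\lambda$-Lipschitz extension with both properties.
\end{mytheorem}

\begin{proof}
Example~\ref{ex:hull} shows that (3) implies (2), and Lemma~\ref{lem:loop} that (2) implies (1).

Assume (1), and form the space $X$ with $K=\widehat\Gamma$ and $o=\gamma(1)$. The lift of $\gamma$ through the trivial signature $1\in X$ is a closed $\lambda$-Lipschitz curve $c:\partial D\to X$. All its points have distance at most $\pi\lambda$ from $1$. For $0\le\rho\le1$ and $\zeta\in\partial D$, let $\Phi(\rho\zeta)$ be the point on the geodesic from $1$ to $c(\zeta)$ at distance $\rho\,d(1,c(\zeta))$ from $1$. By Theorem~\ref{th:cat} this is well defined, and comparison with a Euclidean triangle gives
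\[
d(\Phi(\rho\zeta),\Phi(\rho\zeta'))\le\rho\,d(c(\zeta),c(\zeta')).
\]
Along radii we have $d(\Phi(\rho\zeta),\Phi(\rho'\zeta))\le\pi\lambda|\rho-\rho'|$. Hence $\Phi$ is Lipschitz with constant $\sqrt{1+\pi^2}\,\lambda\le4\lambda$. Its projection $\pi\circ\Phi:\bar D\to\widehat\Gamma$ extends $\gamma$ and has the same Lipschitz bound. This proves (3) and, by Example~\ref{ex:hull}, the last assertion.
\end{proof}

\begin{remark}
By (S1), two paths in $\C^d$ with the same initial point have the same signature if and only if the first, followed by the reverse of the second, is a loop bounding a curved flat. Theorem~\ref{th:cat} with $K=\C^d$ shows that each such class contains exactly one shortest path, up to parametrization. This is the complex counterpart of the reduced path of \cite{HL}.
\end{remark}

\begin{remark}
Compact subsets $K\subset\R^d$ are polynomially convex, and a holomorphic disc with real boundary values is constant. By Theorem~\ref{th:disc} the space $X$ then contains no simple closed Lipschitz curve. So all its triangles are tripods, and $X$ is a real tree. A real loop with trivial signature lifts to a loop in this tree, which recovers the theorem of Hambly and Lyons.
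\end{remark}

\begin{remark}
Let $a_1,\dots,a_d\in L^\infty([0,1];\C)$. The Abel equation $v'=\sum_ja_j(x)v^{j+1}$ has a universal center in the sense of \cite{Br} if the path $\gamma(x)=\int_0^x(a_1,\dots,a_d)$ has trivial signature. By Theorem~\ref{th:main} this happens exactly if $\gamma$ is closed and bounds a Lipschitz disc in the polynomial hull of its image. No assumption on the hull is needed. We make no claim about null-homotopies in the hull which are merely continuous.
\end{remark}

\end{document}
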